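\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\eb}{\bar\epsilon}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\pmat}[1]{\begin{pmatrix}#1\end{pmatrix}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
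\DeclareMathOperator{\Nrd}{Nrd}

\begin{document}
\title{Integral modularity at Eisenstein primes and the divided $\beta$-family}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $p\geq5$, we determine in level one and in every even weight $k\geq4$ the kernel of the map from the crystalline deformation ring to the Hecke algebra at the Eisenstein primes attached to twists of $\F_p\oplus\F_p(1)$. It is dual to a twisted form of the divided $\beta$-family of stable homotopy theory.
\end{abstract}

\tableofcontents

\section*{Introduction}

\subsubsection*{The problem}

The purpose of this paper is to measure exactly the difference between a Galois deformation ring and a Hecke algebra at certain Eisenstein primes.

Fix a prime $p\geq5$ and an even integer $k\geq4$. There is a ring which classifies two-dimensional pseudorepresentations of $G_\Q$ that are unramified outside $p$ and crystalline at $p$ with Hodge--Tate weights $0$ and $k-1$, together with their crystalline Frobenius trace $a_p$. It maps onto the Hecke algebra of weight $k$ and level one over $\Z_p$. The integral modularity problem asks for the kernel of this map. In other words, it asks which torsion crystalline representations come from modular forms of the same weight.

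Write $\eb$ for the mod $p$ cyclotomic character. The residual representations
\[\eb^{\,i-1}\oplus\eb^{\,i},\qquad 2i\equiv k\pmod{p-1},\]
play a special role here. Among the semisimple ones which are unramified outside $p$ and have determinant $\eb^{\,k-1}$, only these admit a nonzero map to their own Tate twist. Because of this map, Poitou--Tate duality allows the global deformation ring one more relation over the local one than its codimension accounts for, and the usual reason for flatness over $\Z_p$ is lost.

We solve the problem for these residual representations. The ordinary case is immediate (Remark \ref{rempseudo}), so we localize where $a_p$ is topologically nilpotent, and write
\[\phi:R\to\T\]
for the resulting map. Precise definitions are in Sections \ref{seccrys} and \ref{secaux}.

\subsubsection*{Earlier work}

In characteristic zero, residually reducible representations are known to be modular by the work of Skinner--Wiles \cite{SW} and Pan \cite{Pan}. Integral theorems at Eisenstein primes in weight $2$ were proved by Calegari--Emerton \cite{CE} and Wake--Wang-Erickson \cite{WWE}. In large weight the local crystalline deformation rings become complicated. Bao \cite{Bao} showed, by patching the coherent cohomology of modular curves at non-Eisenstein ideals, that adjoining $a_p$ produces Cohen--Macaulay rings. Bao--Bergdall--Levin \cite{BBL} count the modular points on their components, again for irreducible residual representations.

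Hsu, Pozzi and Wang-Erickson \cite{HPW} have formulated the problem for all residual representations at once, in squarefree level. They find two obstructions to injectivity, one caused by $E_2$ in weight $2$ and one caused by the Hasse invariant in levels greater than one, and they conjecture that there are no others \cite[Conjecture 1.2.1]{HPW}. For our map $\phi$, their conjecture predicts an isomorphism. The theorem below shows that a third term is needed, computes it, and lists the weights in which it vanishes.

This term is familiar in topology. Miller, Ravenel and Wilson \cite{MRW} computed the $2$-line of the Adams--Novikov spectral sequence, which is generated by the divided $\beta$-family. Behrens \cite{Beh} described that family by congruences between modular forms, using supersingular points and an auxiliary level $\ell$. Section \ref{secpolar} is a twisted version of his argument. Our theorem links these groups to Galois deformations.

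\subsubsection*{The main result}

Let $W=W(\overline\F_p)$. Let $W\ps{u}$ be the deformation ring of a formal group of height $2$ over $\overline\F_p$, let $\omega$ be the module of invariant differentials of the universal deformation, and put
\[\mc L=\omega^{k}\otimes_{W\ps{u}}W\ps{u}/(p^\infty,u^\infty).\]
The automorphism group $\bS$ of the formal group acts on $\mc L$. It is the unit group of the maximal order in the quaternion division algebra over $\Q_p$, so it has a reduced norm $\Nrd:\bS\to\Z_p^\times$. Let $\psi:\Z_p^\times\to\Z_p^\times$ be the character with $\psi(z)^2=z^k$ and $\psi(z)\equiv z^i\pmod p$, and let $\mc L^\psi$ be the submodule on which $\bS$ acts by $\psi\circ\Nrd$. Finally, put $e_0=1$ and $e_n=p^n+p^{n-1}-1$ for $n\geq1$.

\begin{theorem*}
The kernel $\mf a$ of $\phi$ is finite, and there is an isomorphism
\[\Hom(\mf a,\Q_p/\Z_p)\otimes_{\Z_p}W\cong\mc L^\psi.\]
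The minimal number of generators of the abelian group $\mf a$ is the number of positive integers $m\equiv i\pmod{p-1}$ such that
\[0<m(p+1)-k\leq(p-1)e_{v_p(m)}.\]
\end{theorem*}

This is proved as Theorem \ref{thmmain}. It follows that $\phi$ is an isomorphism when $k=(p+1)p^n$, while for any fixed $d$ its kernel needs at least $d$ generators for a density one set of even weights. It also follows that the $2$-line of the Adams--Novikov spectral sequence embeds, degree by degree, in the duals of these kernels. See Corollary \ref{cormain}.

\subsubsection*{Outline of the proof}

The proof compares $R$ with a Hecke algebra at an auxiliary level $\ell$, where $\ell$ is a prime generating $\Z_p^\times$ topologically.

Once ramification at $\ell$ is allowed, the global deformation ring is cut out of the local one by a single equation (Section \ref{secdef}). The local crystalline ring with $a_p$ adjoined is Cohen--Macaulay (Section \ref{seccrys}). Hence the analogue $R'$ of $R$ at level $\ell$ is flat over $\Z_p$, and results in characteristic zero suffice to identify it with a Hecke algebra $\T'$ (Section \ref{secaux}). Under this identification $U_\ell$ becomes one particular eigenvalue $\alpha$ of Frobenius at $\ell$.

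It follows that the Pontryagin dual of $R$ consists of the $p$-adic modular forms of level one whose $\alpha$-stabilization is classical (Section \ref{secpadic}). Such a form may have poles at the supersingular points. Its polar part is an automorphic form on a definite quaternion algebra, and stabilization kills this form exactly when it generates the one-dimensional constituent of the Eisenstein representation at $\ell$. Strong approximation identifies these polar parts with $\mc L^\psi$ (Section \ref{secpolar}). We count them in Section \ref{seccount}.

The device of matching a Hecke eigenvalue at a ramified place with a Frobenius eigenvalue, in order to single out a constituent of an Eisenstein representation, is classical for $GL_2$. Mundy \cite{Mun} has developed it for classical groups.

\subsubsection*{Remark on the results used}

Besides standard facts on modular forms and Taylor--Wiles patching, we use the Breuil--M\'ezard conjecture for $GL_2(\Q_p)$ \cite{Kis09,Pas,HT}, Pan's modularity theorem \cite{Pan}, the vanishing of adjoint Selmer groups \cite{NT}, a theorem of Bella\"iche--Khare \cite{BK}, and the calculations of \cite{MRW}. Each is stated where it is needed. We make no assertion about other residual representations, or about the kernel in general level.

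\subsubsection*{Notation and conventions}

The symbols $p$, $k$, $i$, $\psi$, $W$, $\mc L$, $\bS$ and $e_n$ keep the meanings given above. We fix a prime $\ell$ which generates $\Z_p^\times$ topologically. Thus $\ell\not\equiv\pm1\pmod p$, and $\ell$ is not a $p$th power in $\Q_p$.

We write $G$ and $G'$ for the Galois groups over $\Q$ of the maximal extensions unramified outside $\{p,\infty\}$ and $\{p,\ell,\infty\}$, respectively. We write $G_p$ for the absolute Galois group of $\Q_p$ and $I_p$ for its inertia group. Frobenius elements are arithmetic. The cyclotomic character $\epsilon$ has Hodge--Tate weight $1$. A representation is \textit{crystalline of weight $k$} if it is crystalline with Hodge--Tate weights $0$ and $k-1$, and its \textit{Frobenius trace} is the trace of Frobenius on $D_{\mathrm{cris}}$ of its dual.

A \textit{point} of a complete noetherian local $\Z_p$-algebra is a continuous homomorphism to the ring of integers of a finite extension of $\Q_p$. If the algebra is reduced and $\Z_p$-flat with finite residue field, then an element vanishing at all points is zero. We allow our local rings to be zero. The Pontryagin dual of $A$ is denoted by $A^\vee$.

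Modular curves are regarded as stacks over $\Z_p$. Their automorphism groups have order prime to $p$.

\section{Deformation rings}
\label{secdef}

We begin by comparing the deformation theories of $G$, $G'$ and $G_p$.

\begin{lemma}
\label{lemcoh}
Let $M$ be one of the characters $\eb^{-1}$, $1$, $\eb$.
\begin{enumerate}[label=(\alph*)]
\item The map $H^1(G',M)\to H^1(G_p,M)$ is injective. In the three cases its source has dimension $1,1,2$, and its target has dimension $1,2,2$.
\item The map $H^2(G',M)\to H^2(G_p,M)$ is injective.
\item We have $\dim H^1(G,M)=1$ and $H^2(G,M)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The local dimensions follow from local duality and the local Euler characteristic formula. For both $G$ and $G'$, the global Euler characteristic formula reads $\dim H^1=1+\dim H^2$ in all three cases.

For $M=1$, part (a) is class field theory, since $\ell\not\equiv1\pmod p$. For $M=\eb$ it is Kummer theory, since $p$ and $\ell$ form a basis of $\Q_p^\times/(\Q_p^\times)^p$. For $M=\eb^{-1}$ we have $H^1(\Q_\ell,M)=0$, because $\ell^2\not\equiv1\pmod p$. A class which is trivial at $p$ is therefore unramified everywhere. It vanishes by Herbrand's theorem, as $B_2=1/6$ is a $p$-adic unit. The source is nonzero by the Euler characteristic formula, which finishes (a).

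That formula now gives $H^2(G',M)=0$ for $M\neq\eb$. The group $H^2(G',\eb)$ is the $p$-torsion in the Brauer group of $\Z[1/p\ell]$, and it is detected by the invariant at $p$. This proves (b). Finally $H^1(G,\eb)$ is spanned by the class of $p$, so $\dim H^1(G,M)\leq1$ in all cases, and (c) follows.
\end{proof}

Fix $\tau\in G_p$ with $\eb(\tau)\neq1$. Every class in $H^1(\cdot,\eb^{\pm1})$ has a unique representing cocycle which vanishes at $\tau$. By the lemma there is a representation
\[\bar\rho=\pmat{\eb^{\,i-1}&\bar b\\0&\eb^{\,i}}:G\to GL_2(\F_p),\qquad\bar b(\tau)=0,\]
which is nonsplit on $G_p$. For $\Pi\in\{G,G',G_p\}$, it is the only nonsplit extension of $\eb^{\,i}$ by $\eb^{\,i-1}$ as a representation of $\Pi$, up to isomorphism. Let $R_\Pi$ be its universal deformation ring with determinant $\epsilon^{k-1}$.

We always write a deformation as $\rho=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $\rho(\tau)$ diagonal. This determines $\rho$ up to diagonal conjugation, and we have
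\begin{equation}
\label{eqnentries}
a(g)=\frac{\tr\rho(g\tau)-d(\tau)\tr\rho(g)}{a(\tau)-d(\tau)},\qquad b(g)c(g')=a(gg')-a(g)a(g').
\end{equation}

\begin{proposition}
\label{propdef}
Let $\Pi\in\{G,G',G_p\}$.
\begin{enumerate}[label=(\alph*)]
\item The ring $R_\Pi$ is topologically generated by traces.
\item Every irreducible representation $\Pi\to GL_2(\overline\Q_p)$ with determinant $\epsilon^{k-1}$ and semisimplified reduction $\eb^{\,i-1}\oplus\eb^{\,i}$ comes from a point of $R_\Pi$.
\item The maps $R_{G_p}\to R_{G'}\to R_G$ are surjective, and the kernel of the first is generated by one element $h$.
\item We have $R_G\cong\Z_p\ps{x,y}$. Moreover, $R_G$ is the universal pseudodeformation ring of $\eb^{\,i-1}\oplus\eb^{\,i}$ on $G$ with determinant $\epsilon^{k-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), we must show that a deformation to the dual numbers with constant trace is trivial. By \eqref{eqnentries}, its entries $a$ and $d$ are constant and $c=0$. Since $H^1(\Pi,\eb^{-1})$ is a line, $b$ is then a scalar multiple of $\bar b$, so the deformation is trivial. Part (b) is Ribet's lemma together with the uniqueness of $\bar\rho$.

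For (c), let $C(M)$ be the mapping fiber of $R\Gamma(G',M)\to R\Gamma(G_p,M)$. For $M=\eb^{-1},1,\eb$, Lemma \ref{lemcoh} gives $H^1(C(M))=0$ and $\dim H^2(C(M))=0,1,0$. These three characters are the constituents of $\ad^0\bar\rho$. Hence
\[H^1(C(\ad^0\bar\rho))=0,\qquad\dim H^2(C(\ad^0\bar\rho))\leq1.\]
The first statement shows that $R_{G_p}\to R_{G'}$ is injective on tangent spaces, so it is surjective. Let $K$ be its kernel. A nonzero $R_{G_p}$-linear map $K\to\F_p$ defines a quotient $A$ of $R_{G_p}$ which is a small extension of $R_{G'}$. The obstruction to lifting the universal deformation of $G'$ to $A$, compatibly with the given lift on $G_p$, lies in $H^2(C(\ad^0\bar\rho))$ and depends linearly on the map. It is nonzero, since $R_{G_p}\to A$ does not factor through $R_{G'}$. So $K$ is principal by Nakayama's lemma. The second map is surjective by (a).

By Lemma \ref{lemcoh} (c) we have $H^2(G,\ad^0\bar\rho)=0$, and then $\dim H^1(G,\ad^0\bar\rho)=2$ by the Euler characteristic formula. Thus $R_G\cong\Z_p\ps{x,y}$. The pseudodeformation ring surjects onto $R_G$ by (a). Its reducibility ideal is principal, because both $H^1(G,\eb^{\pm1})$ are lines \cite[\S1.5]{BC}. The quotient by this ideal is the deformation ring of a character of $G$, which is a power series ring in one variable. So the pseudodeformation ring is a quotient of a power series ring in two variables, and the surjection is an isomorphism.
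\end{proof}

Let $J\subset R_{G_p}$ be the ideal generated by $p$, the entries $c(g)$ for $g\in G_p$, and the elements $a(g)-\epsilon(g)^{i-1}$ for $g\in I_p$.

\begin{lemma}
\label{lemJ}
The ideal $JR_{G'}$ is maximal.
\end{lemma}

\begin{proof}
Consider a deformation of $\bar\rho|_{G'}$ to the dual numbers on which $J$ vanishes. Its entry $c$ defines a class in $H^1(G',\eb)$ which is trivial at $p$. By Lemma \ref{lemcoh}, and because $c(\tau)=0$, we get $c=0$. Then $a\eb^{\,1-i}$ defines a class in $H^1(G',\F_p)$ which is unramified at $p$, and such a class is zero. So the trace is constant, and the deformation is trivial by Proposition \ref{propdef} (a).
\end{proof}

\section{Crystalline deformation rings}
\label{seccrys}

We recall the following from \cite{Kis08}. There is a unique reduced, $\Z_p$-flat quotient $R^{\mathrm{cr}}$ of $R_{G_p}$ whose points are the deformations which are crystalline of weight $k$. It is equidimensional of dimension $2$, its generic fiber is regular, and there is an element $a_p\in R^{\mathrm{cr}}[1/p]$ whose value at each point is the Frobenius trace. These values are integral, so $a_p$ is integral over $R^{\mathrm{cr}}$. The same statements hold for the framed deformation rings, with fixed determinant, of any two-dimensional residual representation; there the dimension is $5$.

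\begin{definition}
\label{defR}
Let $Z$ be the local factor of the finite $R^{\mathrm{cr}}$-algebra $R^{\mathrm{cr}}[a_p]$ in which $a_p$ is topologically nilpotent. We put
\[R=R_G\otimes_{R_{G_p}}Z,\qquad R'=R_{G'}\otimes_{R_{G_p}}Z=Z/(h).\]
\end{definition}

The representation attached to any point of $Z$ is irreducible, since its Frobenius trace is not a unit. If $I$ denotes the kernel of the surjection $R_{G_p}\ps X\to Z$ which sends $X$ to $a_p$, then
\begin{equation}
\label{eqnI}
R=R_G\ps X/IR_G\ps X,\qquad R'=R_{G'}\ps X/IR_{G'}\ps X.
\end{equation}

\begin{remark}
\label{rempseudo}
By Proposition \ref{propdef} (a) and (b), the ring $Z$ is also obtained by adjoining $a_p$ to the reduced, flat crystalline quotient of the local pseudodeformation ring and taking the non-ordinary factor. By part (d) of that proposition, $R$ is therefore the pseudodeformation ring described in the introduction. Since $R$ carries a genuine representation whose restriction to $G_p$ comes from $Z$, imposing the crystalline condition on representations, or on Cayley--Hamilton representations, gives the same ring.

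There is an ordinary factor only if $i\equiv0$ or $1\pmod{p-1}$. On it, the local pseudorepresentation is a sum of two characters with prescribed restrictions to $I_p$. By Lemma \ref{lemJ}, the corresponding global ring is a quotient of $\Z_p$, so it equals the Hecke algebra $\Z_p$ of the Eisenstein series.
\end{remark}

\begin{proposition}
\label{propfiber}
Every prime ideal of $Z$ which contains $p$ contains the image of $J$.
\end{proposition}

\begin{proof}
The representation $\bar\rho|_{G_p}$ has only scalar endomorphisms. So the geometric Breuil--M\'ezard conjecture holds for it by \cite[Theorem 1.1]{Pas}. It says that the cycle of $R^{\mathrm{cr}}/p$ is a sum of cycles attached to Serre weights, each of which is the special fiber of a twist of a crystalline deformation ring of weight $k'$ with $2\leq k'\leq p+1$.

In these weights, an irreducible crystalline representation has irreducible reduction \cite{BLZ}. So all points of the rings in question are reducible. On each of their irreducible components we then have $c=0$ by \eqref{eqnentries}, and $a|_{I_p}$ is a fixed character with values in the ring of coefficients. Hence $J$ vanishes on their reduced special fibers.
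\end{proof}

We will also need a global consequence of the Breuil--M\'ezard conjecture. It follows from \cite{Kis09,Pas,HT} by the multiplicity argument of \cite[\S2.2]{Kis09}; see \cite[\S1.5 and \S4]{BBL} for the version over $\Q$ in minimal level.

\begin{theorem}
\label{thmBM}
Let $\bar\sigma:G_\Q\to GL_2(\F_p)$ be modular with determinant $\eb^{\,k-1}$, and assume that its image contains $SL_2(\F_p)$. Assume that inertia at every prime other than $p$ acts unipotently, and let $N$ be the conductor. Then every irreducible component of the framed crystalline deformation ring of $\bar\sigma|_{G_p}$ of weight $k$ and determinant $\epsilon^{k-1}$ contains a point coming from an eigenform in $S_k(\Gamma_0(N))$ which lifts $\bar\sigma$.
\end{theorem}

Step 2 of the next proof is Bao's argument \cite{Bao}. We apply it to the semisimplification of $\bar\rho|_{G_p}$, which is easy to globalize, and then pass to $\bar\rho|_{G_p}$ itself.

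\begin{proposition}
\label{propCM}
The ring $Z$ is Cohen--Macaulay.
\end{proposition}

\begin{proof}
Let $Z^\square$ be defined as $Z$ was, but starting from the framed deformation ring of the split representation $\eb^{\,i-1}\oplus\eb^{\,i}$ of $G_p$. We first show that $Z^\square$ is Cohen--Macaulay, and we may assume that it is nonzero.

\textit{Step 1}. We globalize the split representation. The elliptic curve
\[E:\ y^2+xy=x^3-p^p\]
has $c_4=1$ and discriminant $p^p(1-432p^p)$, so it is semistable. It has split multiplicative reduction at $p$. Its Tate parameter lies in $p^p(1+p^p\Z_p)$ and is therefore a $p$th power. Hence $E[p]|_{G_p}\cong1\oplus\eb$.

The mod $p$ representation of a semistable curve is either surjective or has semisimplification $1\oplus\eb$ \cite[Proposition 1]{Ser96}. The second case is excluded by $\#E(\F_2)=4$. So $\bar\sigma=E[p]\otimes\eb^{\,i-1}$ satisfies the hypotheses of Theorem \ref{thmBM}, and $\bar\sigma|_{G_p}\cong\eb^{\,i-1}\oplus\eb^{\,i}$.

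\textit{Step 2}. We patch. For this step, extend scalars to $\mc O=W(\F_{p^2})$; this does not affect the Cohen--Macaulay property. Let $Q$ be a product of distinct Taylor--Wiles primes for $\bar\sigma$, with a chosen Frobenius eigenvalue at each. Let $\Delta_Q$ be the maximal $p$-quotient of $(\Z/Q)^\times$, and let $\Gamma_Q$ be the kernel of $\Gamma_0(NQ)\to\Delta_Q$. Let $\T_Q$ be the localization of the full Hecke algebra of $S_k(\Gamma_Q,\mc O)$ at the maximal ideal determined by $\bar\sigma$, by $T_p=0$, and by the chosen eigenvalues for $U_r$ with $r\mid Q$.

The modular curve for $\Gamma_Q$ is an \'etale $\Delta_Q$-cover of the one for $\Gamma_0(NQ)$, cusps included. Since $k>2$, the sheaf of cusp forms has no $H^1$, even modulo $p$. So $S_k(\Gamma_Q,\mc O)$ is free over $\mc O[\Delta_Q]$, with invariants $S_k(\Gamma_0(NQ),\mc O)$. After localization, the latter module is isomorphic to that of level $N$, as usual for Taylor--Wiles primes. By $q$-expansion duality, $\T_Q$ is then free over $\mc O[\Delta_Q]$, with coinvariants $\T_1$.

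Twist the Galois representation over $\T_Q$ by the inverse square root of the diamond character. The result has determinant $\epsilon^{k-1}$, is crystalline of weight $k$ at $p$, and is minimally ramified at the primes dividing $N$. The image of the corresponding global deformation ring in the reduced ring $\T_Q$ contains the diamond operators and all $T_r$ and $U_r$ with $r\neq p$. Moreover $a_p$ maps to a unit multiple of $T_p$. So this deformation ring and $a_p$ together generate $\T_Q$.

The minimal deformation conditions are formally smooth. The Taylor--Wiles--Kisin construction, framed at $p$, therefore gives a surjection
\[Z^\square\ps{x_1,\dotsc,x_g}\to\T_\infty,\]
where $\T_\infty$ is finite and free over a power series ring over $\mc O$ of the same dimension as the source. Also $\T_\infty$ surjects, as a $Z^\square$-algebra, onto the framed version of $\T_1$. Thus $\T_\infty$ is Cohen--Macaulay, and its spectrum is a union of irreducible components of the spectrum of the source. These components are disjoint after inverting $p$, so Theorem \ref{thmBM} shows that all of them occur. As the source is reduced, the surjection is an isomorphism. So $Z^\square$ is Cohen--Macaulay.

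\textit{Step 3}. We describe $Z^\square$ in terms of $Z$. Let $Z^\tau$ be the quotient of $Z^\square$ on which the image of $\tau$ is diagonal. Conjugation by $\left(\begin{smallmatrix}1&y\\z&1\end{smallmatrix}\right)$ identifies $Z^\square$ with $Z^\tau\ps{y,z}$. So $Z^\tau$ is reduced, flat and Cohen--Macaulay.

Let $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be the deformation of $\bar\rho|_{G_p}$ over $Z$, and let $\mf c$ be the ideal generated by the values of $c$. Consider the graded ring and representation
\[A=Z[t,\mf ct^{-1}]\subset Z[t,t^{-1}],\qquad\rho_A=\pmat{a&bt\\ct^{-1}&d}.\]
Let $\widehat A$ be the completion of $A$ at the maximal ideal $\mf n=(\mf m_Z,t,\mf ct^{-1})$. It is flat over $\Z_p$, and it is reduced because $A$ is reduced and excellent. We claim that $Z^\tau\cong\widehat A$.

At a point of $\widehat A$, the ideal $\mf c\subset tA$ does not vanish, because points of $Z$ are irreducible. So $t\neq0$ there, and $\rho_A$ specializes to a conjugate of the representation at the underlying point of $Z$. Hence $\rho_A$ defines a map $Z^\tau\to\widehat A$ respecting $a_p$. Its image contains $Z$ by Proposition \ref{propdef} (a). It contains $\mf ct^{-1}$, and it contains $t$ because $b$ takes a unit value. So the map is surjective.

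For injectivity, we show that every point of $Z^\tau$ factors through $\widehat A$. Such a point is an irreducible representation $\left(\begin{smallmatrix}a_0&b_0\\c_0&d_0\end{smallmatrix}\right)$. Let $t_0$ generate the ideal spanned by the values of $b_0$. Then $\left(\begin{smallmatrix}a_0&b_0/t_0\\c_0t_0&d_0\end{smallmatrix}\right)$ has nonsplit upper triangular reduction. After scaling $t_0$ by a unit, it is therefore the specialization of $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ at a point of $Z$. Sending $t$ to $t_0$ extends this to the required point of $\widehat A$. The claim follows.

\textit{Step 4}. We now know that $A_{\mf n}$ is Cohen--Macaulay. The prime ideal $\mf m_Z[t,t^{-1}]\cap A$ is homogeneous, so it is contained in $\mf n$. The localization of $A$ at this prime is thus Cohen--Macaulay. It equals the localization of $Z[t,t^{-1}]$ at $\mf m_Z[t,t^{-1}]$, which is faithfully flat over $Z$. Hence $Z$ is Cohen--Macaulay.
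\end{proof}

\section{Modularity at the auxiliary level}
\label{secaux}

Let $\mc H$ be the polynomial ring over $\Z_p$ in the operators $T_r$ for all primes $r$. Let $\mc H'$ be the same ring with $U_\ell$ in place of $T_\ell$. In either ring, the usual weight $k$ operators $T_n$ for $n\geq1$ form a basis. Define maximal ideals
\begin{align*}
\mf m&=(p,\ T_p,\ T_r-r^{i-1}-r^i\ \text{for }r\neq p)\subset\mc H,\\
\mf m'&=(p,\ T_p,\ U_\ell-\ell^{i-1},\ T_r-r^{i-1}-r^i\ \text{for }r\neq p,\ell)\subset\mc H'.
\end{align*}
Let $\T$ be the localization at $\mf m$ of the Hecke algebra of $M_k(SL_2(\Z),\Z_p)$, and let $\T'$ be the localization at $\mf m'$ of the Hecke algebra of $M_k(\Gamma_0(\ell),\Z_p)$. Eisenstein series are ordinary, so both are cuspidal. Consequently the map
\begin{equation}
\label{eqnduality}
\lambda\mapsto\sum_{n\geq1}\lambda(T_n)q^n
\end{equation}
identifies $\T^\vee$ and $(\T')^\vee$ with the corresponding localizations of the spaces of modular forms with coefficients in $\Q_p/\Z_p$.

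Fix a Frobenius element at $\ell$ in $G'$. Its characteristic polynomial over $R_{G'}$ has the distinct roots $\ell^{i-1}$ and $\ell^i$ modulo the maximal ideal. Let $\alpha\in R_{G'}^\times$ be the root lifting $\ell^{i-1}$.

Call a newform \textit{relevant} if it has weight $k$, level $1$ or $\ell$ and trivial character, is non-ordinary at $p$, and has semisimplified reduction $\eb^{\,i-1}\oplus\eb^{\,i}$. By Proposition \ref{propdef} (b) and local-global compatibility at $p$, a relevant newform $f$ defines a point of $R'$. If $f$ has level $1$, exactly one of its two stabilizations belongs to $\mf m'$. If $f$ has level $\ell$, its Frobenius eigenvalues at $\ell$ are $a_\ell(f)$ and $\ell a_\ell(f)$. Since $\ell^2\not\equiv1\pmod p$, this forces $a_\ell(f)\equiv\ell^{i-1}$, so $f$ belongs to $\mf m'$. In both cases $U_\ell$ acts by the value of $\alpha$.

Thus $\T'$ is reduced, and its points are the relevant newforms. By Proposition \ref{propdef} (a) and the Chebotarev density theorem, we obtain surjections
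\[\phi':R'\to\T',\qquad\phi:R\to\T.\]
They send $\tr(\Frob_r)$ to $T_r$ and $a_p$ to $T_p$, and $\phi'(\alpha)=U_\ell$.

\begin{proposition}
\label{propaux}
The map $\phi'$ is an isomorphism.
\end{proposition}

\begin{proof}
We may assume $Z\neq0$. By Proposition \ref{propfiber} and Lemma \ref{lemJ}, the ring $Z/(h,p)$ is artinian. Since $Z$ is Cohen--Macaulay of dimension $2$, the sequence $h,p$ is regular. So $R'=Z/(h)$ is finite and flat over $\Z_p$. It remains to show that $R'[1/p]$ is reduced and that its points are relevant newforms.

A point of $R'$ gives an odd, irreducible representation $\rho$ of $G'$ which is crystalline of weight $k$. For $p\geq5$, Pan's theorem \cite[Theorem 1.0.2]{Pan} says that an odd, irreducible, residually reducible representation $G_\Q\to GL_2(\overline\Q_p)$ which is finitely ramified and potentially semistable with distinct Hodge--Tate weights is modular up to twist. So $\rho$ comes from a newform $f$ of weight $k$, trivial character and $\ell$-power level.

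Inertia at $\ell$ acts on $\rho$ through a pro-$p$ group. The eigenvalues $\zeta^{\pm1}$ of a generator are permuted by the $\ell$th power map, so they are $p$-power roots of unity with $\zeta^{\ell^2-1}=1$. Hence $\zeta=1$, and $f$ has level $1$ or $\ell$. So $f$ is relevant.

The tangent space of $R'[1/p]$ at $\rho$ consists of the classes in $H^1(G',\ad^0\rho)$ which are crystalline at $p$. The local component of $f$ at $\ell$ is generic, so $H^0(\Q_\ell,\ad^0\rho(1))=0$ and every class is unramified at $\ell$. The tangent space is therefore $H^1_f(\Q,\ad^0\rho)$. This group vanishes for every non-CM newform of weight at least $2$ \cite[Theorem B]{NT}. A newform of squarefree level and trivial character does not have CM, so we are done.
\end{proof}

\section{\texorpdfstring{$p$}{p}-adic modular forms}
\label{secpadic}

We now describe $R^\vee$ as a space of $p$-adic modular forms. Let $\mc X$ be the compactified modular curve of level one, and let $\mc X^{\mathrm{ord}}$ be its ordinary locus, including the cusp. Put
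\[M=\varinjlim_nH^0(\mc X_{\Z/p^n},\omega^k),\qquad V=\varinjlim_nH^0(\mc X_{\Z/p^n}^{\mathrm{ord}},\omega^k),\qquad P=V/M.\]
Define $M'$, $V'$ and $P'$ in the same way for $\Gamma_0(\ell)$. We call the elements of $M$ and $M'$ \textit{classical}. All these groups are divisible, and elements of $V$ and $V'$ are determined by their $q$-expansions.

We recall some facts from \cite{Ser73,Katz}. An element of $V[p^n]$ has the $q$-expansion of a modular form mod $p^n$ of some weight $k'\equiv k\pmod{p^{n-1}(p-1)}$. The operators $T_r$ for $r\neq p$ act on $V$. So do the operator $U$ and the operator $F:f(q)\mapsto f(q^p)$, which commute with these $T_r$ and satisfy $UF=1$. We let $T_p$ act by $U+p^{k-1}F$. This makes $V$ an $\mc H$-module containing $M$.

Modulo $p$, the operator $U$ strictly lowers any filtration greater than $p+1$ \cite[\S2.2]{Ser73}. A filtration which is at most $p+1$ and congruent to $k$ modulo $p-1$ is at most $k$, since $k\geq4$. So $T_p$ is locally nilpotent on $P[p]$, and hence on $P$. In particular, every element of $V$ generates a finite $\mc H$-module, and the localization $V_{\mf m}$ is a direct summand of $V$.

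By Proposition \ref{propdef} (d), the pseudorepresentations in the weights $k'$ give an action of $R_G$ on the localization of $V$ at the part of $\mf m$ away from $T_p$. Letting $X$ act by $T_p$, we make $V_{\mf m}$ a discrete module over $R_G\ps X$. Let $t_n\in R_G\ps X$ be the image of $T_n$ under the homomorphism $\mc H\to R_G\ps X$ with $T_r\mapsto\tr(\Frob_r)$ and $T_p\mapsto X$.

\begin{proposition}
\label{propbig}
The map $\lambda\mapsto f_\lambda=\sum_{n\geq1}\lambda(t_n)q^n$ is an isomorphism of $R_G\ps X$-modules from $R_G\ps X^\vee$ to $V_{\mf m}$.
\end{proposition}

\begin{proof}
Elements of $V_{\mf m}$ have no constant term, since $T_p$ multiplies the constant term by a unit. So the map $V_{\mf m}\to R_G\ps X^\vee$ sending $f$ to $t\mapsto a_1(tf)$ is injective, and we must show that it is surjective. As $V_{\mf m}$ is divisible, it suffices to check this on $p$-torsion. By duality, we must show that $\F_p\ps{x,y,X}$ acts faithfully on $V_{\mf m}[p]$.

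Bella\"iche and Khare proved that every local component of the level one mod $p$ Hecke algebra, formed in all weights with the operators away from $p$, has dimension at least $2$ \cite[Theorem III]{BK}. Our residual representation does occur there, namely in $\theta^jE_{p+1}$ for $j\geq1$ with $j\equiv i-1\pmod{p-1}$, where $\theta=q\,d/dq$. So $R_G/p=\F_p\ps{x,y}$ acts faithfully on the corresponding part of $V[p]$. The ordinary summand of this part lies in $M[p]$ and is finite. Since $\F_p\ps{x,y}$ is a domain, it acts faithfully on the other summand $V_{\mf m}[p]$.

Let $K$ be the kernel of $U$ on $V_{\mf m}[p]$. Then $V_{\mf m}[p]=\bigoplus_{j\geq0}F^jK$, so $\F_p\ps{x,y}$ acts faithfully on $K$. Now let $\sum_{j\geq j_0}g_jX^j$ be a series with $g_j\in\F_p\ps{x,y}$ and $g_{j_0}\neq0$. For $f\in K$, it sends $F^{j_0}f$ to $g_{j_0}f$, and this is nonzero for some $f$.
\end{proof}

There are two degeneracy maps $\delta_1,\delta_2:V\to V'$, both preserving classical forms. Viewing a point of level $\Gamma_0(\ell)$ as an $\ell$-isogeny $\varphi:E\to E'$, they are given by
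\[(\delta_1f)(\varphi)=f(E),\qquad(\delta_2f)(\varphi)=\varphi^*f(E').\]
The $q$-expansions of these forms are $f(q)$ and $\ell^kf(q^\ell)$. We define the \textit{stabilization map}
\[s:V_{\mf m}\to V',\qquad s(f)=\delta_1f-\delta_2\bigl((\ell\alpha)^{-1}f\bigr),\]
where $\alpha$ acts through $R_G$. It induces a map $\bar s:P_{\mf m}\to P'$.

\begin{proposition}
\label{propstab}
Let $\lambda\in R_G\ps X^\vee$. Then $\lambda$ factors through $R$ if and only if $s(f_\lambda)$ is classical.
\end{proposition}

\begin{proof}
Consider the homomorphism $\mc H'\to R_{G'}\ps X$ with $T_r\mapsto\tr(\Frob_r)$, $T_p\mapsto X$ and $U_\ell\mapsto\alpha$. It has dense image, and it sends $\mf m'$ into the maximal ideal. Let $t_n'$ be the image of $T_n$, and let $\lambda'$ be the pullback of $\lambda$ to $R_{G'}\ps X$.

Comparing Euler factors at $\ell$, we see that the image of $t_n'$ in $R_G\ps X$ is $t_n-\ell^{k-1}\alpha^{-1}t_{n/\ell}$, where $t_{n/\ell}=0$ if $\ell\nmid n$. Therefore
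\[s(f_\lambda)=\sum_{n\geq1}\lambda'(t_n')q^n.\]
If $\lambda'$ factors through $\T'$, this form is classical by \eqref{eqnduality}. Conversely, suppose that it is classical. The restriction of $\lambda'$ to $\mc H'$ is $T\mapsto a_1(Ts(f_\lambda))$, so it factors through the Hecke algebra of level $\ell$. It also kills a power of $\mf m'$, so it factors through $\T'$. By density, so does $\lambda'$.

By Proposition \ref{propaux} and \eqref{eqnI}, the functional $\lambda'$ factors through $\T'$ if and only if it kills $IR_{G'}\ps X$. Since $R_{G'}\to R_G$ is surjective, this holds if and only if $\lambda$ kills $IR_G\ps X$.
\end{proof}

\section{Polar parts}
\label{secpolar}

In this section we compute the kernel of $\bar s$. The argument is a form of Ihara's lemma for definite quaternion algebras; compare \cite{Beh}.

For a supersingular elliptic curve $E$ over $\overline\F_p$, let $\mc L(E)$ be the module $\mc L$ formed from the formal group of $E$. A prime-to-$p$ quasi-isogeny $\varphi:E\to E'$ induces an isomorphism $\varphi^*:\mc L(E')\to\mc L(E)$.

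Since $H^1(\mc X_{\Z/p^n},\omega^k)=0$, the group $P$ is the direct limit of the first local cohomology groups of $\omega^k$ along the supersingular locus. By the Serre--Tate theorem, an element of $P\otimes W$ is thus a rule $\Phi$ which assigns to each supersingular $E$ an element $\Phi(E)\in\mc L(E)$, compatibly with isomorphisms. There is a similar description of $P'\otimes W$. The maps $\delta_1$ and $\delta_2$ are given by the same formulas as before, and for $r\neq p$ we have
\begin{equation}
\label{eqnhecke}
(T_r\Phi)(E)=r^{-1}\sum_{\varphi:E\to E'}\varphi^*\Phi(E'),
\end{equation}
where the sum is over the quotients of $E$ by its $r+1$ subgroups of order $r$.

Fix a supersingular curve $E_0$, and identify $\mc L(E_0)$ with $\mc L$. Let $\bS^1$ be the kernel of the reduced norm. A central element $z\in\Z_p^\times\subset\bS$ has norm $z^2$ and acts on $\mc L$ by $z^k$. The squares have index $2$ in $\Z_p^\times$, so
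\begin{equation}
\label{eqnsplit}
\mc L^{\bS^1}=\mc L^\psi\oplus\mc L^{\psi'},
\end{equation}
where $\psi'$ is the product of $\psi$ with the quadratic character.

For $x\in\mc L^\psi$, define $\Phi_x\in P\otimes W$ by
\[\Phi_x(E)=\psi(\deg\varphi)^{-1}\varphi^*x,\]
where $\varphi:E\to E_0$ is any isogeny of degree prime to $p$. This does not depend on $\varphi$, by the definition of $\mc L^\psi$. For every prime-to-$p$ quasi-isogeny $\varphi:E\to E'$ we then have
\begin{equation}
\label{eqnequiv}
\varphi^*\Phi_x(E')=\psi(\deg\varphi)\Phi_x(E).
\end{equation}
By \eqref{eqnhecke}, it follows that
\begin{equation}
\label{eqneigen}
T_r\Phi_x=\psi(r)(1+r^{-1})\Phi_x\qquad(r\neq p).
\end{equation}
We make the same definition for $x\in\mc L^{\psi'}$, with $\psi'$ in place of $\psi$.

\begin{proposition}
\label{propihara}
The map $x\mapsto\Phi_x$ is an isomorphism from $\mc L^\psi$ to $\ker(\bar s)\otimes W$.
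\end{proposition}

\begin{proof}
The map is injective, as $\Phi_x(E_0)=x$. By \eqref{eqneigen} and the local nilpotence of $T_p$ on $P$, the element $\Phi_x$ lies in $P_{\mf m}\otimes W$. By \eqref{eqneigen} for $r=\ell$, it is killed by
\[(\alpha-\psi(\ell)\ell^{-1})(\alpha-\psi(\ell)).\]
The second factor is a unit, so $\ell\alpha$ acts on $\Phi_x$ by $\psi(\ell)$. Now \eqref{eqnequiv} gives $\bar s(\Phi_x)=0$.

Conversely, let $\Phi\in\ker(\bar s)\otimes W$, and put $\Psi=(\ell\alpha)^{-1}\Phi$. Then $\Phi(E)=\varphi^*\Psi(E')$ for every $\ell$-isogeny $\varphi:E\to E'$. So $\Phi$ is compatible with pullback along any quasi-isogeny $\varphi_2^{-1}\varphi_1$, where $\varphi_1$ and $\varphi_2$ are $\ell$-isogenies with the same target. Every element of degree $1$ in $\Hom(E,E'')[1/\ell]$ is $\ell^{-n}$ times an isogeny of degree $\ell^{2n}$, and is thus an isomorphism or a composite of such quasi-isogenies. So $\Phi$ is compatible with all these elements.

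We use two consequences of strong approximation for the norm one group of $\End(E_0)\otimes\Q$. First, the elements of degree $1$ in $\End(E_0)[1/\ell]$ are dense in $\bS^1$. Second, $\Hom(E,E_0)[1/\ell]$ contains an element of degree $1$ for every supersingular $E$.

The action of $\bS$ on the discrete module $\mc L$ is continuous. So the first fact and \eqref{eqnsplit} give $\Phi(E_0)=x+x'$ with $x\in\mc L^\psi$ and $x'\in\mc L^{\psi'}$. The second fact then gives $\Phi=\Phi_x+\Phi_{x'}$. Hence $\Phi_{x'}$ lies in $P_{\mf m}\otimes W$. But its $T_\ell$-eigenvalue is congruent to $-(\ell^{i-1}+\ell^i)$, which differs from $\ell^{i-1}+\ell^i$ modulo $p$. So $x'=0$.
\end{proof}

\section{Counting invariants}
\label{seccount}

We next compute the $p$-torsion in $\mc L^\psi$. For integers $\kappa>0$ and $\iota$ with $2\iota\equiv\kappa\pmod{p-1}$, let $H(\kappa,\iota)$ be the subspace of
\[\omega^\kappa\otimes\overline\F_p\ps u/(u^\infty)\]
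on which $\bS$ acts by $\Nrd^\iota$. Thus $\mc L^\psi[p]=H(k,i)$. Put
\[\Sigma(\kappa,\iota)=\{m>0\ :\ m\equiv\iota\!\!\pmod{p-1},\quad0<m(p+1)-\kappa\leq(p-1)e_{v_p(m)}\},\]
and for $m\equiv\iota\pmod{p-1}$ write $j_\kappa(m)$ for the integer $(m(p+1)-\kappa)/(p-1)$.

The untwisted case is known. By Morava's change of rings theorem (see \cite[Chapter 6]{Rav}), the space $H(\kappa,0)$ is the extension of scalars to $\overline\F_p$ of the degree $2\kappa$ part of
\[\Ext^0_{BP_*BP}\bigl(BP_*,v_2^{-1}BP_*/(p,v_1^\infty)\bigr).\]
Here $v_1$ and $v_2$ have degrees $2(p-1)$ and $2(p^2-1)$, and $v_1$ is $u$ times a generator of $\omega^{p-1}$ modulo $p$. By \cite[Theorem 5.3]{MRW}, this $\F_p[v_1]$-module is the direct sum of $\F_p[v_1^{\pm1}]/\F_p[v_1]$, which lies in negative degrees, and of cyclic modules indexed by $n\geq0$ and integers $s$ prime to $p$. The module indexed by $(n,s)$ has basis $x_n^s/v_1^j$ for $1\leq j\leq e_n$, where $x_n$ is homogeneous and $x_n\equiv v_2^{p^n}\pmod{(p,v_1)}$.

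Setting $m=sp^n(p-1)$, we obtain for every $b\geq1$ that
\begin{equation}
\label{eqnMRW}
\dim H(\kappa,0)[u^b]=\#\{m\in\Sigma(\kappa,0):j_\kappa(m)\leq b\}.
\end{equation}

\begin{proposition}
\label{propcount}
We have $\dim_{\overline\F_p}\mc L^\psi[p]=\#\Sigma(k,i)$.
\end{proposition}

\begin{proof}
An element $g\in\bS$ acts on $\omega/(p,u)$ by its image $\bar g\in\F_{p^2}^\times$, and $\bar g^{p+1}\equiv\Nrd(g)$. So if $\xi$ generates $\omega^{p+1}$, then $\bS$ acts on $\xi^{p^n}$ by $\Nrd$ modulo $(p,u^{p^n})$.

Choose $c>0$ with $c\equiv-i\pmod{p-1}$, choose $n$ with $p^n>k$, and put $\kappa=k+cp^n(p+1)$. Multiplication by $\xi^{cp^n}$ is an isomorphism
\[H(k,i)[u^{p^n}]\cong H(\kappa,0)[u^{p^n}].\]
For $m\equiv i\pmod{p-1}$, we have $j_\kappa(m+cp^n)=j_k(m)$. If this number lies between $1$ and $p^n$, then $0<m<p^n$, so $v_p(m+cp^n)=v_p(m)$. Therefore \eqref{eqnMRW} gives
\[\dim H(k,i)[u^{p^n}]=\#\{m\in\Sigma(k,i):j_k(m)\leq p^n\}.\]
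Now let $n$ tend to infinity.
\end{proof}

\begin{lemma}
\label{lemsigma}
The following statements hold for both choices of $i$ modulo $p-1$.
\begin{enumerate}[label=(\alph*)]
\item If $k=(p+1)p^n$ with $n\geq0$, then $\Sigma(k,i)$ is empty.
\item For every $d\geq1$, we have $\#\Sigma(k,i)\geq d$ for a density one set of even integers $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), an element of $\Sigma(k,i)$ would have the form $m=p^n+t(p-1)/2$ with $t\geq1$, and then $j_k(m)=t(p+1)/2$. Let $v=v_p(m)$. If $v\leq n$, then $p^v\mid t$, so $j_k(m)\geq3p^v>e_v$. If $v>n$, then $t(p-1)/2\geq p^v-p^{v-1}$, so $j_k(m)\geq(p+1)p^{v-1}>e_v$. Both cases contradict the definition of $\Sigma(k,i)$.

For (b), let $K=\lfloor k/(p+1)\rfloor$, with base $p$ expansion $\sum K_np^n$. Suppose that $K_n=1$ and $K_{n-1}=p-1$, and let $m_n$ be the least multiple of $p^n$ greater than $K$. Then $v_p(m_n)=n$, and
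\[0<m_n(p+1)-k\leq(p+1)p^{n-1}\leq(p-1)e_n,\qquad m_n\equiv1+\sum_{t\geq n}K_t\pmod{p-1}.\]
Suppose now that the expansion of $K$ contains $d(p-1)$ consecutive copies of the pair of digits $(1,p-1)$. The resulting integers $m_n$ are distinct, and successive ones differ by $1$ modulo $p-1$. So each residue class contains $d$ of them. Since the integers whose expansion contains a given string have density one, (b) follows.
\end{proof}

\section{The kernel}

We can now assemble the preceding sections. Recall that $p\geq5$, that $k\geq4$ is even, and that $2i\equiv k\pmod{p-1}$.

\begin{theorem}
\label{thmmain}
Let $\mf a$ be the kernel of the surjection $\phi:R\to\T$.
\begin{enumerate}[label=(\alph*)]
\item The ring $R$ is finite over $\Z_p$, and $\mf a$ is its torsion subgroup.
\item There is an isomorphism $\mf a^\vee\otimes_{\Z_p}W\cong\mc L^\psi$. For each prime $r\neq p$, the element $\tr(\Frob_r)$ acts on $\mf a$ by $\psi(r)(1+r^{-1})$.
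\item We have $\dim_{\F_p}\mf a/p\mf a=\#\Sigma(k,i)$. In particular, $\phi$ is an isomorphism if and only if $\Sigma(k,i)$ is empty.
\end{enumerate}
\end{theorem}

\begin{proof}
The ring $R$ is a quotient of $R'$, which equals $\T'$ by Proposition \ref{propaux}. So $R$ is finite over $\Z_p$, and $R[1/p]$ is reduced. Its points are the relevant newforms whose Galois representations are unramified at $\ell$, and these are the ones of level one. Hence $R[1/p]=\T[1/p]$. Since $\T$ is torsion free, this proves (a).

Under the isomorphism of Proposition \ref{propbig}, the subgroup $\T^\vee$ corresponds to $M_{\mf m}$ by \eqref{eqnduality}, and the subgroup $R^\vee$ corresponds to $s^{-1}(M')$ by Proposition \ref{propstab}. Therefore
\[\mf a^\vee=R^\vee/\T^\vee\cong s^{-1}(M')/M_{\mf m}=\ker(\bar s)\]
as $R_G\ps X$-modules. Part (b) now follows from Proposition \ref{propihara} and \eqref{eqneigen}. Taking $p$-torsion and applying Proposition \ref{propcount} gives (c).
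\end{proof}

\begin{corollary}
\label{cormain}
Keep the notation of the theorem.
\begin{enumerate}[label=(\alph*)]
\item If $k=(p+1)p^n$ with $n\geq0$, then $R=\T$ for both choices of $i$.
\item For every $d\geq1$, there is a density one set of even weights $k$ for which $\dim\mf a/p\mf a\geq d$ for both choices of $i$.
\item Assume that $(p-1)\mid k$ and $i=0$. Then
\[\bigl(\mf a/p^{1+v_p(k)}\mf a\bigr)^\vee\cong\Ext^{0,2k}_{BP_*BP}\bigl(BP_*,v_2^{-1}BP_*/(p^\infty,v_1^\infty)\bigr).\]
Consequently $\Ext^{2,2k}_{BP_*BP}(BP_*,BP_*)$ is isomorphic to a subgroup of $\mf a^\vee$, and the exponent of $\mf a$ is unbounded as $k$ varies.
\end{enumerate}
\end{corollary}

\begin{proof}
Parts (a) and (b) follow from Lemma \ref{lemsigma}.

In (c), the elements $\psi(z)-1$ generate the ideal $(p^{1+v_p(k)})$, while the elements $\psi'(z)-1$ generate the unit ideal. So \eqref{eqnsplit} gives $\mc L^{\bS}=\mc L^\psi[p^{1+v_p(k)}]$. By Morava's change of rings theorem, $\mc L^{\bS}$ is the extension of scalars to $W$ of the displayed $\Ext$ group. The isomorphism now follows from Theorem \ref{thmmain} (b), since a finite abelian $p$-group is determined up to isomorphism by its extension of scalars to $W$. Finally, in positive degrees the chromatic spectral sequence realizes $\Ext^2_{BP_*BP}(BP_*,BP_*)$ inside the displayed group, and it contains elements of arbitrarily large order \cite[Theorem 2.6 and \S7]{MRW}.
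\end{proof}

\begin{remark}
The smallest weight with a nonzero kernel is $k=p+3$, where $i=2$ and $m=2$. For $p=5$ this case can be made explicit. We have $\T=0$, as there are no cusp forms of weight $8$ and level one. Taking $\ell=2$, the ring $\T'=\Z_5$ is that of the form
\[\eta(z)^8\eta(2z)^8=q-8q^2+12q^3+\dotsb.\]
By the theorem, $R=\mf a$ is a nonzero quotient of $\Z_5$ which is killed by $12-\tfrac43\psi(3)=120$. So $R=\F_5$.

The element $\beta_1$ of the stable homotopy groups of spheres appears in weight $k=p^2-p$, where $i=0$ and $m=p-1$.
\end{remark}

\begin{thebibliography}{MRW77}

\bibitem[Bao26]{Bao} C. Bao, \textit{Applications of patching the coherent cohomology of modular curves}, arXiv:2604.12830.

\bibitem[BBL26]{BBL} C. Bao, J. Bergdall and B. Levin, \textit{On the distribution of modular points on deformation spaces}, arXiv:2612.50741.

\bibitem[Beh09]{Beh} M. Behrens, \textit{Congruences between modular forms given by the divided $\beta$ family in homotopy theory}, Geom. Topol. 13 (2009).

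\bibitem[BC09]{BC} J. Bella\"iche and G. Chenevier, \textit{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem[BK15]{BK} J. Bella\"iche and C. Khare, \textit{Level 1 Hecke algebras of modular forms modulo $p$}, Compos. Math. 151 (2015).

\bibitem[BLZ04]{BLZ} L. Berger, H. Li and H. J. Zhu, \textit{Construction of some families of 2-dimensional crystalline representations}, Math. Ann. 329 (2004).

\bibitem[CE05]{CE} F. Calegari and M. Emerton, \textit{On the ramification of Hecke algebras at Eisenstein primes}, Invent. Math. 160 (2005).

\bibitem[HPW26]{HPW} C. Hsu, A. Pozzi and C. Wang-Erickson, \textit{Universal modularity conjectures for elliptic modular forms: obstructions}, arXiv:2612.04287.

\bibitem[HT15]{HT} Y. Hu and F. Tan, \textit{The Breuil--M\'ezard conjecture for non-scalar split residual representations}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

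\bibitem[Kat73]{Katz} N. Katz, \textit{$p$-adic properties of modular schemes and modular forms}, in Modular functions of one variable III, Lecture Notes in Math. 350 (1973).

\bibitem[Kis08]{Kis08} M. Kisin, \textit{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem[Kis09]{Kis09} M. Kisin, \textit{The Fontaine--Mazur conjecture for $GL_2$}, J. Amer. Math. Soc. 22 (2009).

\bibitem[MRW77]{MRW} H. Miller, D. Ravenel and W. S. Wilson, \textit{Periodic phenomena in the Adams--Novikov spectral sequence}, Ann. of Math. 106 (1977).

\bibitem[Mun26]{Mun} S. Mundy, \textit{Degeneration of monodromy in the theory of Eisenstein congruences for classical groups}, arXiv:2609.04703.

\bibitem[NT23]{NT} J. Newton and J. Thorne, \textit{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).

\bibitem[Pan22]{Pan} L. Pan, \textit{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).

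\bibitem[Pa\v s15]{Pas} V. Pa\v sk\=unas, \textit{On the Breuil--M\'ezard conjecture}, Duke Math. J. 164 (2015).

\bibitem[Rav86]{Rav} D. Ravenel, \textit{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

\bibitem[Ser73]{Ser73} J.-P. Serre, \textit{Formes modulaires et fonctions z\^eta $p$-adiques}, in Modular functions of one variable III, Lecture Notes in Math. 350 (1973).

\bibitem[Ser96]{Ser96} J.-P. Serre, \textit{Travaux de Wiles (et Taylor, \dots), partie I}, Ast\'erisque 237 (1996).

\bibitem[SW99]{SW} C. Skinner and A. Wiles, \textit{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).

\bibitem[WWE20]{WWE} P. Wake and C. Wang-Erickson, \textit{The rank of Mazur's Eisenstein ideal}, Duke Math. J. 169 (2020).

\end{thebibliography}

\end{document}
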